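\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathfrak A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bS}{\mathbf S}
\newcommand{\bM}{\mathbf M}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bj}{\mathbf j}
\newcommand{\E}{\mathrm{(E)}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\sca}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Canonical Drude weight of quantum spin chains\\ at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mastropietro and Porta proved that the canonical, or real-time, Drude weight of a weakly interacting spin chain equals the Euclidean one at zero temperature. They left positive temperatures open. We remove the weak coupling assumption, and we express the canonical Drude weight through Euclidean correlations at every positive temperature. We then compute it for two classes of models. It vanishes, with a power-law bound, for every real finite-range spin-$\frac12$ chain with $U_q(\mathfrak{sl}_2)$ symmetry, $q>1$, whether integrable or not. It also vanishes for the isotropic Heisenberg chain. In particular, the zero-field XXZ chain with anisotropy of modulus at least one has no ballistic spin transport at any positive temperature. The proofs approximate the current by the time derivative of a nonlocal charge of a long interval.
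\end{abstract}

\section{Introduction}

The Drude weight measures the part of a current that never decays. Its canonical definition comes from Kubo's formula. It involves real-time correlations of an infinite system at arbitrarily long times, and for interacting chains these are rarely under control.

At {\it zero temperature}, Benfatto and Mastropietro \cite{BM} computed an imaginary-time Drude weight for weakly interacting, non-integrable chains. Mastropietro and Porta \cite{MP} proved that it equals the canonical one. Their Wick rotation replaces the adiabatic parameter $\eta$ by a Matsubara frequency, with an error $O(\eta^{-2}\beta^{-1})$. It therefore gives no information on the limit $\eta\to0$ at fixed $\beta$, and they posed this limit as an open problem. The method has since been extended to nonlinear response \cite{GLMP,PSS}, again for temperatures below a power of $\eta$.

At {\it positive temperature} the Drude weight is conjectured to vanish for non-integrable chains \cite{CZP,ZNP}. For the XXZ chain at zero field, with anisotropy $\lambda$, it is expected to be positive for $|\lambda|<1$ and zero for $|\lambda|\ge1$; see the review \cite{Rev}. Rigorous lower bounds come from Mazur's inequality \cite{IP} and from quasi-local charges \cite{P11,PI}. The vanishing is supported by the thermodynamic Bethe ansatz \cite{Z}, by generalized hydrodynamics \cite{IDN}, and by upper bounds derived from the Bethe ansatz description of the eigenstates \cite{CP,CS}. We know of no mathematical proof. The difficulty is that one must exclude every conserved quantity that could overlap with the current.

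This paper has two results. Theorem \ref{thm:wick} extends the equivalence theorem of \cite{MP} to all finite-range chains that conserve the magnetization. It improves the error for the current response to $O(\eta^{-1}\beta^{-1})$, and it gives a Euclidean formula for the canonical Drude weight at every $\beta<\infty$. The main result is Theorem \ref{thm:main}. It shows that the canonical Drude weight is {\it zero at every positive temperature} for the isotropic Heisenberg chain, and for all real finite-range chains with $U_q(\mathfrak{sl}_2)$ symmetry, $q>1$. The second class contains the XXZ chain with $\lambda>1$ and an infinite-dimensional family of deformations. For this class the proof makes no use of integrability.

Several ingredients are not new. Theorem \ref{thm:wick} rests on spectral theory. Conductivity measures for interacting lattice systems appear in \cite{BP}, and the reconstruction of real-time correlations from Matsubara data goes back to \cite{BaM,CDV}. The Hilbert space of extensive observables is treated in \cite{Doy}. Bounding transport by writing the current as a time derivative plus a remainder is a standard strategy; see for instance \cite{Hu}. For the Heisenberg chain we use the Yangian generator from which Prosen \cite{P14} derived a {\it lower} bound on the diffusion constant. The quantum group symmetry of the XXZ chain is described in \cite{PS}, and chaotic chains with this symmetry are studied in \cite{GZ,DG}. The link between the total spin and the extremum of a height function belongs to the theory of crystals and of Pitman's transform \cite{BBO}. The closest work we know is that of Gopalakrishnan and Vasseur \cite{GV}, who use the height representation in Temperley--Lieb chains to study frozen domain walls and long-lived coherences at high temperature. Our contribution is to build trial observables from these nonlocal charges, and to control them in the Gibbs state at any positive temperature.

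Section \ref{sec:def} defines the models and the canonical transport coefficients, and Section \ref{sec:alt} their Euclidean and thermal versions. Section \ref{sec:eq} states the known results that we use. Sections \ref{sec:wick} and \ref{sec:main} contain the two theorems and their proofs. Section \ref{sec:concl} lists what remains open. Two computations are left to the appendices.

\section{Models and transport coefficients}\label{sec:def}

Let $\cA_I$ be the algebra generated by the spin-$\frac12$ operators $S^1_x,S^2_x,S^3_x$, $x\in I\subset\mathbb Z$. Put $S_x^\pm=S^1_x\pm iS^2_x$ and $M_I=\sum_{x\in I}S^3_x$. We write $a_x$ for the translate of an observable $a$ by $x$.

Fix a self-adjoint $h\in\cA_{[0,R]}$ that commutes with $M_{[0,R]}$. The Hamiltonian on a ring of $L$ sites is $\cH=\sum_xh_x$, and $\langle\cdot\rangle_{\beta,L}$ is its Gibbs state. The time evolution is $\tau_t$, with generator $\delta(A)=i\sum_x[h_x,A]$. The basic example is the XXZ chain at zero field,
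\begin{equation}\label{xxz}
h=g\,(S^1_0S^1_1+S^2_0S^2_1+\lambda S^3_0S^3_1),\qquad g\in\mathbb R\setminus\{0\}.
\end{equation}
The models of \cite{MP} are obtained by adding a field and a finite-range $S^3S^3$ interaction.

Let $V_x=\sum_{y=x+1-R}^{x}h_y$ be the sum of the terms that cross the bond $(x,x+1)$. The spin current and the diamagnetic term are
\begin{equation}
j_x=i[V_x,M_{[x+1,x+R]}],\qquad \Delta=[X,[X,h]],\qquad X=\sum_{y=0}^RyS^3_y .
\end{equation}
The continuity equation reads $\delta(S^3_x)=j_{x-1}-j_x$. For the models of \cite{MP}, $j$ and $\Delta$ are the current and the kinetic energy density used there.

For a local self-adjoint $a$ and $p\in\frac{2\pi}L\mathbb Z$, set $\hat a_p=\sum_xe^{-ipx}a_x$ and
\begin{equation}
G^a_{T,\beta,L}(\eta,p)=-\frac iL\int_{-T}^0dt\,e^{\eta t}\,\langle[\tau_t(\hat a_p),\hat a_{-p}]\rangle_{\beta,L},\qquad\eta>0 .
\end{equation}
The current response and the density response are
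\begin{equation}\label{HK}
H_{T,\beta,L}=-G^j_{T,\beta,L}-\langle\Delta\rangle_{\beta,L},\qquad K_{T,\beta,L}=G^{S^3}_{T,\beta,L}.
\end{equation}
Omitting the index $L$, and then the index $T$, means taking the corresponding limit. The {\it canonical Drude weight} is
\begin{equation}
D_\beta=\lim_{\eta\to0^+}\lim_{p\to0}H_\beta(\eta,p).
\end{equation}
At zero temperature one sets $H_\infty=\lim_{T\to\infty}\lim_{\beta\to\infty}H_{T,\beta}$, and likewise $K_\infty$. This defines $D_\infty$ and the susceptibility $\kappa_\infty=\lim_{p\to0}\lim_{\eta\to0^+}K_\infty(\eta,p)$. The limit $\beta\to\infty$ is taken along any sequence on which the infinite-volume Gibbs states converge. Such sequences exist by compactness. As in \cite{MP}, we take Kubo's formula as a definition.

\section{Euclidean and thermal Drude weights}\label{sec:alt}

For a Matsubara frequency $\eta=2\pi k/\beta$, $k\ge1$, let
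\begin{equation}
G^{a,\E}_{\beta,L}(\eta,p)=\frac1L\int_0^\beta ds\,e^{-i\eta s}\,\langle\tau_{-is}(\hat a_p)\,;\hat a_{-p}\rangle_{\beta,L},
\end{equation}
where $\langle A;B\rangle=\langle AB\rangle-\langle A\rangle\langle B\rangle$. Define $H^\E$ and $K^\E$ from it as in \eqref{HK}. For $\eta>0$ let $\eta_\beta$ be a nearest positive Matsubara frequency. Put $H^\E_\infty(\eta,p)=\lim_{\beta\to\infty}H^\E_\beta(\eta_\beta,p)$, and likewise $K_\infty^\E$. The iterated limits of Section \ref{sec:def} then define $D^\E_\infty$ and $\kappa^\E_\infty$.

In terms of the infinite-volume Gibbs state $\omega_\beta$, the {\it thermal Drude weight} is
\begin{equation}\label{th}
D^{\rm(Th)}_\beta=\lim_{T\to\infty}\frac1T\int_0^Tdt\,C_\beta(t),\qquad C_\beta(t)=\sum_{x\in\mathbb Z}\int_0^\beta ds\;\omega_\beta(\tau_{t-is}(j_x)\,;j_0).
\end{equation}

\section{Gibbs states in one dimension}\label{sec:eq}

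For a finite interval $I$, let $\cH_I$ be the sum of the $h_x$ with $[x,x+R]\subset I$, and let $\rho_I$ be its Gibbs state. Unless stated otherwise, the positive constants $C,c$ may depend on $h$ and $\beta$.

\begin{thm}[Araki; Lieb and Robinson]\label{thm:eq}
Let $0<\beta<\infty$.
\begin{itemize}
\item[(i)] There is a unique KMS state $\omega=\omega_\beta$. It is translation invariant, and it is the limit of $\langle\cdot\rangle_{\beta,L}$.
\item[(ii)] If $A\in\cA_{(-\infty,x]}$ and $B\in\cA_{[x+d,\infty)}$ with $d\geq1$, then $|\omega(A;B)|\le Ce^{-cd}\|A\|\|B\|$.
\item[(iii)] For local $A$, the map $z\mapsto\tau_z(A)$ is entire. For $z$ in a bounded set, $\tau_z(A)$ lies within $O(e^{-n})$ of an operator supported within distance $n$ of the support of $A$.
\item[(iv)] $C^{-1}\rho_I\le\omega|_{\cA_I}\le C\rho_I$ for all finite intervals $I$.
\item[(v)] For local $a$, the ring dynamics $\tau_t(a)$ converges in norm as $L\to\infty$. Moreover, $\|[\tau_t(a_x),a]\|\le Ce^{v|t|-|x|}$ uniformly in $L$, with $C,v$ depending only on $h$ and $a$.
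\end{itemize}
\end{thm}

For (i)--(iii) see \cite{A69,A75,BCP}, and for (v) see \cite{LR}. Item (iv) follows from Araki's bound on expansionals \cite{A69,BCP}. Indeed, let $\cH'$ be obtained from $\cH_\Lambda$, $\Lambda\supset I$, by deleting the terms that cross the ends of $I$. Then $e^{-\beta\cH_\Lambda/2}e^{\beta\cH'/2}$ and its inverse are uniformly bounded. Hence $C^{-1}e^{-\beta\cH'}\le e^{-\beta\cH_\Lambda}\le Ce^{-\beta\cH'}$, and one takes partial traces.

By uniqueness, $\omega$ inherits the symmetries of $h$. Call an operator {\it real}, or {\it imaginary}, if its matrix in the $S^3$ basis is. If $h$ is real, then $\omega$ vanishes on imaginary self-adjoint operators.

On local self-adjoint observables we use the positive semidefinite form
\begin{equation}
\sca ab=\Re\sum_x\omega(a_x;b),\qquad\|a\|_\omega^2=\sca aa .
\end{equation}
Note that $\|a_x-a\|_\omega=0$. By (ii), $\|a\|_\omega^2\le Cn\|a\|^2$ if $a$ is supported on $n$ consecutive sites.

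\section{Wick rotation at all couplings and temperatures}\label{sec:wick}

\begin{thm}[Wick rotation]\label{thm:wick}
For every interaction $h$ as in Section \ref{sec:def}, the following holds.
\begin{itemize}
\item[(i)] Let $\beta<\infty$. At positive Matsubara frequencies, $H_\beta=H^\E_\beta$ and $K_\beta=K^\E_\beta$. For all $\eta,T>0$ and all $p$,
\begin{equation}\label{err}
|H_{T,\beta}(\eta,p)-H^\E_\beta(\eta_\beta,p)|\le C\Big(\frac1{\eta\beta}+e^{-\eta T}\Big),
\end{equation}
where $C$ depends only on $h$.
\item[(ii)] $H_\infty=H_\infty^\E$ and $K_\infty=K^\E_\infty$. The weight $D_\infty$ exists and equals $D^\E_\infty$. Also, $\kappa_\infty=\kappa_\infty^\E$ whenever one of the two exists.
\item[(iii)] For $\beta<\infty$ the weight $D_\beta$ exists. With $\ell_n=\sum_{k=1}^nk^{-1}$,
\begin{equation}\label{eucl}
D_\beta=D^{\rm(Th)}_\beta=\lim_{n\to\infty}\frac1{\ell_n}\sum_{k=1}^n\frac{(-1)^{k-1}}k\binom nkH^\E_\beta\Big(\frac{2\pi k}\beta,0\Big).
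\end{equation}
\end{itemize}
\end{thm}

Items (ii) and (iii) use the next proposition, which is proved at the end of the section.

\begin{prop}\label{prop:mu}
Let $\beta<\infty$. There is a finite, even, positive measure $\mu$ such that
\begin{equation}\label{rep}
C_\beta(t)=\int e^{-i\nu t}\mu(d\nu),\qquad H_\beta(\eta,0)=\int\frac{\eta^2}{\eta^2+\nu^2}\,\mu(d\nu).
\end{equation}
For every local self-adjoint $a$,
\begin{equation}\label{var}
H_\beta(\eta,0)\le2\beta\big(\|j-\delta(a)\|_\omega^2+\eta^2\|a\|_\omega^2\big).
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:wick}]
(i) On the ring, let $E_m$ be the eigenvalues of $\cH$ and $\pi_m$ their Gibbs weights. Define the positive measure
\[
\mu^a_p=\frac1L\sum_{m,n:\,E_m\ne E_n}|\langle m|\hat a_p|n\rangle|^2\,\frac{\pi_m-\pi_n}{E_n-E_m}\,\delta_{E_n-E_m}.
\]
Carrying out the time integrals gives
\begin{equation}\label{fin}
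G^a_{T,\beta,L}(\eta,p)=\int\frac{\nu\,(1-e^{-(\eta-i\nu)T})}{\nu+i\eta}\,\mu_p^a(d\nu),\qquad G^{a,\E}_{\beta,L}(\eta_\beta,p)=\int\frac{\nu}{\nu+i\eta_\beta}\,\mu^a_p(d\nu).
\end{equation}
The two expressions agree for $T=\infty$ and $\eta=\eta_\beta$.

Let $0<|p|\le\pi$. By the continuity equation,
\[
|1-e^{ip}|^2\mu^j_p(\mathbb R)=\int\nu^2\mu_p^{S^3}(d\nu)=\frac1L\big\langle[[\hat S^3_p,\cH],\hat S^3_{-p}]\big\rangle_{\beta,L}.
\]
The right side is at most $Cp^2$, because each $h_x$ commutes with the magnetization of its support. Hence $\mu^j_p(\mathbb R)\le C$. For $a=j$ the two integrands in \eqref{fin} differ by at most $|\eta-\eta_\beta|/\eta+e^{-\eta T}$. This proves \eqref{err} at finite $L$, for $p\neq0$.

By Theorem \ref{thm:eq}(v), $\sum_x\|[\tau_t(a_x),a]\|\le C(1+|t|)$ uniformly in $L$. Dominated convergence gives, for all $T\le\infty$,
\begin{equation}\label{inf}
G^a_{T,\beta}(\eta,p)=-i\int_{-T}^0dt\,e^{\eta t}\sum_xe^{-ipx}\,\omega_\beta([\tau_t(a_x),a]).
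\end{equation}
In particular the limits in $L$ and $T$ exist and commute, and the Euclidean functions converge as well. The right side of \eqref{inf} is continuous in $p$, so \eqref{err} extends to $p=0$.

(ii) By dominated convergence, the right side of \eqref{inf} is jointly continuous in $\eta>0$, in $p$, in $T\le\infty$, and in the state for the weak topology. Since $\eta_\beta\to\eta$, item (i) gives $H_\infty=H^\E_\infty$ and $K_\infty=K^\E_\infty$. By \eqref{rep}, $H_\infty(\eta,0)$ is nonnegative and nondecreasing in $\eta$. So $D_\infty$ exists.

(iii) By continuity in $p$ and by \eqref{rep}, $D_\beta=\mu(\{0\})=D^{\rm(Th)}_\beta$. Also $H_\beta(\eta,0)=\eta\int_0^\infty e^{-\eta t}C_\beta(t)\,dt$. By (i) and the binomial formula, the sum in \eqref{eucl} equals
\[
\int_0^\infty w_n(s)\,C_\beta\Big(\frac{\beta s}{2\pi}\Big)ds=\int_0^\infty(-s\,w_n'(s))\,\bar C(s)\,ds,\qquad w_n(s)=1-(1-e^{-s})^n .
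\]
Here $\bar C(s)$ is the average of $C_\beta$ over $[0,\beta s/2\pi]$. It is bounded and tends to $D_\beta$. The measure $-s\,w_n'(s)\,ds$ is positive and has total mass $\int w_n=\ell_n\to\infty$. It gives mass at most $s_0$ to $[0,s_0]$. This proves \eqref{eucl}.
\end{proof}

\begin{rem}
No Matsubara frequency approximates $\eta\ll1/\beta$, which is the obstruction noted in \cite{MP}. Formula \eqref{eucl} avoids it by using all of them. To evaluate $D_\beta$ we shall use \eqref{var}.
\end{rem}

\begin{proof}[Proof of Proposition \ref{prop:mu}]
Let $A$ be local and self-adjoint with $\omega(A)=0$. In the GNS representation, $\omega(\tau_t(A)A)=\int e^{-i\nu t}\sigma_A(d\nu)$, where $\sigma_A$ is the spectral measure of the generator in the vector $A\Omega$. The KMS condition says that $\sigma_A(-d\nu)=e^{-\beta\nu}\sigma_A(d\nu)$. So the measure $\mu_A=\nu^{-1}(1-e^{-\beta\nu})\sigma_A$ is positive and even. It satisfies $\mu_{\delta(A)}=\nu^2\mu_A$ and
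\[
\int e^{-i\nu t}d\mu_A=\int_0^\beta\omega(\tau_{t-is}(A)A)\,ds,\qquad\int\nu e^{-i\nu t}d\mu_A=\omega([\tau_t(A),A]).
\]
Since $2\tanh(\beta\nu/2)/\nu\le\beta$, we have $\mu_A(\mathbb R)\le\beta\,\omega(A^2)$. For bounded $f\ge0$, the map $A\mapsto(\int f\,d\mu_A)^{1/2}$ is a seminorm.

For local $a$ put $a^{[\ell]}=(2\ell)^{-1/2}\sum_{x=0}^{\ell-1}(a_x-a_{x+\ell})$. This observable has zero mean, and $\omega((a^{[\ell]})^2)\to\|a\|^2_\omega$ as $\ell\to\infty$. Let $\mu_\ell=\mu_{j^{[\ell]}}$. By Theorem \ref{thm:eq}(ii),(iii), the sum in \eqref{th} converges absolutely and locally uniformly in $t$. Hence the Fourier transform of $\mu_\ell$ tends to the continuous function $C_\beta$, and $\mu_\ell$ converges weakly to a measure $\mu$ with this Fourier transform. By Theorem \ref{thm:eq}(v) and \eqref{inf},
\[
G^j_\beta(\eta,0)=\lim_{\ell\to\infty}\int\frac\nu{\nu+i\eta}\,d\mu_\ell=\int\frac{\nu^2}{\nu^2+\eta^2}\,d\mu .
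\]
Next, $j^{[\ell]}=\delta(X_\ell)$ with $X_\ell=(2\ell)^{-1/2}\sum_x(\ell-|x-\ell|)_+S^3_x$. Therefore $\mu_\ell(\mathbb R)=\sum_y\omega([[X_\ell,h_y],X_\ell])$. Of these terms, $2\ell-O(1)$ are equal to $-\omega(\Delta)/2\ell$, and the others add up to $O(1/\ell)$. So $\mu(\mathbb R)=-\omega(\Delta)$, which proves \eqref{rep}.

Finally, take $f=\eta^2/(\eta^2+\nu^2)$, so that $f\le1$ and $\nu^2f\le\eta^2$. Apply the triangle inequality for the seminorm to $j^{[\ell]}=(j-\delta(a))^{[\ell]}+\delta(a^{[\ell]})$. Letting $\ell\to\infty$ gives \eqref{var}.
\end{proof}

\section{Vanishing of the Drude weight at positive temperature}\label{sec:main}

Fix $q>1$. On an interval $I$, the generators of $U_q(\mathfrak{sl}_2)$ are $M_I$ and
\begin{equation}\label{gen}
\cS^\pm_I=\sum_{x\in I}q^{M_{I\cap(-\infty,x)}}\,S^\pm_x\,q^{-M_{I\cap(x,\infty)}} .
\end{equation}
We call $h$ {\it $q$-invariant} if it is real and commutes with $M_{[0,R]}$ and $\cS^\pm_{[0,R]}$. By \eqref{gen}, $h_x$ then commutes with $\cS^\pm_I$ whenever $[x,x+R]\subset I$.

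The simplest example is the Temperley--Lieb generator $e_0=|\xi\rangle\langle\xi|$. Here $\xi=q^{-1/2}|\!\up\dn\rangle-q^{1/2}|\!\dn\up\rangle$ is annihilated by $\cS^\pm_{[0,1]}$. Explicitly,
\begin{equation}\label{TL}
e_0=-2(S^1_0S^1_1+S^2_0S^2_1)-(q+q^{-1})\big(S^3_0S^3_1-\tfrac14\big)-\tfrac12(q-q^{-1})(S^3_0-S^3_1).
\end{equation}
Every self-adjoint polynomial in the $e_x$ with real coefficients is $q$-invariant. An example is $h=e_0+g'(e_0e_1+e_1e_0)$, a deformation of the Heisenberg chain with second-neighbour exchange. Quantum group symmetry does not require integrability; see \cite{GZ,DG} for chaotic examples.

\begin{thm}[Absence of ballistic transport]\label{thm:main}
Let $0<\beta<\infty$.
\begin{itemize}
\item[(i)] Let $h$ be $q$-invariant for some $q>1$. For every $\alpha<2/5$ there is $C$ such that
\begin{equation}
0\le H_\beta(\eta,0)\le C\eta^\alpha,\qquad0<\eta\le1 .
\end{equation}
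In particular $D_\beta=0$.
\item[(ii)] For the isotropic Heisenberg chain, $h=g\,\bS_0\cdot\bS_1$ with $g$ of either sign, $D_\beta=0$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
For the XXZ chain \eqref{xxz} with $|\lambda|\ge1$, $D_\beta=0$ for all $0<\beta<\infty$. If one adds a magnetization-conserving interaction $h'$ of fixed range, then $D_\beta\to0$ as $\|h'\|\to0$.
\end{cor}

\begin{proof}
The last term of \eqref{TL} telescopes. So $-\frac g2e_0$ gives the same chain as \eqref{xxz} with $\lambda=(q+q^{-1})/2$. Together with item (ii), this covers $\lambda\ge1$. Rotating every other spin by $\pi$ about the third axis maps $(g,\lambda)$ to $(-g,-\lambda)$ and preserves $D_\beta$.

For the second claim, $\tau_t$ depends continuously on the interaction, and so does $\omega_\beta$, by uniqueness of the KMS state. By \eqref{inf}, so does $H_\beta(\eta,0)$. Hence $D_\beta=\inf_\eta H_\beta(\eta,0)$ is upper semicontinuous.
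\end{proof}

We need the standard decomposition of the representation \eqref{gen}; see \cite{KS}. Put $[s]=(q^s-q^{-s})/(q-q^{-1})$. The Hilbert space of $I$ is an orthogonal sum of irreducible subspaces. A subspace of spin $J$ has an orthonormal basis $|u,w\rangle$, labelled by integers $u,w\ge0$ with $u+w=2J$, such that
\begin{equation}\label{irrep}
M_I|u,w\rangle=\tfrac12(u-w)|u,w\rangle,\qquad\cS^-_I|u,w\rangle=\sqrt{[u][w+1]}\;|u-1,w+1\rangle .
\end{equation}
Let $\cJ_I$ be the operator equal to $J$ on the subspaces of spin $J$. It is determined by $[\cJ_I+\frac12]^2=\cS^-_I\cS^+_I+[M_I+\frac12]^2$. Set
\[
u_I=\cJ_I+M_I,\qquad w_I=\cJ_I-M_I .
\]
These are commuting real operators. They commute with every $q$-invariant term supported in $I$.

The following picture motivates the proof, but is not used in it. Regard the partial sums of $S^3_x$ as a height function on $I$. For large $q$, $\cJ_I$ is the rise from the left end to the maximum, plus the descent from the maximum to the right end. Only the two boundary terms of the Hamiltonian change $\cJ_I$. If the maximum is far from both ends, the rate of change is the sum of the two boundary currents. So the current is a time derivative, except on a rare event.

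The next proposition collects the estimates that we need. Its proof comes after that of the theorem. We write $\omega(M_I=m)$ for the expectation of a spectral projection, and similarly for other operators.

\begin{prop}\label{prop:tech}
Let $0<\beta<\infty$.
\begin{itemize}
\item[(i)] For any $h$, $\sup_m\omega(M_I=m)\le C|I|^{-1/2}$. In particular $\chi:=\|S^3_0\|^2_\omega>0$.
\item[(ii)] If $h$ is $q$-invariant, then $\omega(\cJ_I^2)\le C|I|$, and for $k\ge1$,
\[
\omega\big(\min(u_I,w_I)\le k\big)\le Ck|I|^{-1/2}.
\]
\item[(iii)] Let $x$ be the left end of $I$, let $I'=I\setminus\{x\}$, and let $\Psi:\mathbb Z^2\to\mathbb R$. Then
\[
\|\Psi(u_I,w_I)-\Psi(u_{I'}+2S^3_x,w_{I'})\|\le\sup_{u,w\ge0}q^{-u}|\Psi(u,w)-\Psi(u-1,w-1)| .
\]
If $x$ is the right end, the same holds with $\Psi(u_{I'},w_{I'}-2S^3_x)$ on the left and $q^{-w}$ on the right.
\item[(iv)] Let $A^1,\dots,A^n$, $n\ge2$, be fixed local observables of zero mean. Then
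\[
\sum_{|x_2|,\dots,|x_n|\le4N}|\omega(A^1_0A^2_{x_2}\cdots A^n_{x_n})|\le CN^{\lfloor n/2\rfloor-1}.
\]
For $n=4$, the difference between this correlation and the sum of its three ordered pairings is absolutely summable over $(x_2,x_3,x_4)\in\mathbb Z^3$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Fix $0<\varepsilon<1/10$. For large $N$ put
\[
I=[1,N],\qquad r=\lceil N^\varepsilon\rceil,\qquad\Lambda=N^{2\varepsilon}.
\]
Constants may depend on $\varepsilon$.

\medskip\noindent{\it Step 1: the trial observable.}
Choose a smooth function $\zeta$ with $|s|\le\zeta(s)\le|s|+1$, and $\zeta(s)=|s|$ for $|s|\ge1$. Choose a smooth function $\psi$ with $\psi(y)=y$ for $y\le1$, and $\psi(y)=0$ for $y\ge2$. On $\mathbb R^2$ define
\[
\Phi(u,w)=2\Lambda\,\psi\Big(\frac{u+w}{2\Lambda}-\frac12\zeta\Big(\frac{u-w}\Lambda\Big)\Big),\qquad\Psi(u,w)=u+w-\Phi(u,w).
\]
The argument of $\psi$ lies between $\Lambda^{-1}\min(u,w)-\frac12$ and $\Lambda^{-1}\min(u,w)$. Therefore:
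\begin{itemize}
\item[(a)] where $\min(u,w)\le\Lambda$, $\Psi$ is a function of $u-w$ only;
\item[(b)] where $\min(u,w)\ge3\Lambda$, $\Phi=0$;
\item[(c)] the derivatives of $\Phi$ of order $k\ge1$ are bounded by $C_k\Lambda^{1-k}$, and $|\Phi|\le C\Lambda$ for $u,w\ge0$.
\end{itemize}
We shall apply \eqref{var} to
\[
a=\tfrac14\Psi(u_I,w_I).
\]
By (c) and Proposition \ref{prop:tech}(ii), $\omega(a^2)\le CN$. Also $\|a\|\le CN$. In the sum defining $\|a\|^2_\omega$, use the Cauchy--Schwarz inequality for $|x|\le2N$ and clustering for $|x|>2N$. This gives
\begin{equation}\label{anorm}
\|a\|_\omega^2\le CN^2 .
\end{equation}

\medskip\noindent{\it Step 2: its time derivative.}
The terms of the Hamiltonian inside $I$ commute with $a$. Hence $\delta(a)=i[V_0,a]+i[V_N,a]$.

Let $B=[1,r]$, $u'=u_{[r+1,N]}$ and $w'=w_{[r+1,N]}$. Remove the sites of $B$ one at a time, using Proposition \ref{prop:tech}(iii). The magnetization of the sites already removed commutes with all operators on the remaining ones. So at each step the proposition is applied to functions $\Psi(\cdot+s,\cdot)$ with $|s|\le r$. By (a), the increment in its bound vanishes for $u\le\Lambda-r$. By (c), the increment is always bounded. Thus
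\[
\|4a-\Psi(u'+2M_B,w')\|\le Cr\,q^{-(\Lambda-r)}\le CN^{-2}.
\]
Now $V_0\in\cA_{[1-R,R]}$ commutes with $u'$ and $w'$, and $i[V_0,M_B]=j_0$. Therefore, in operator norm,
\begin{equation}\label{left}
4i[V_0,a]=2j_0-f+O(N^{-2}),\qquad f=i[V_0,\Phi(u'+2M_B,w')].
\end{equation}
At the right end put $\tilde B=[N-r+1,N]$, and note that $i[V_N,-M_{\tilde B}]=j_N$. The same argument gives
\[
4i[V_N,a]=2j_N-\tilde f+O(N^{-2}),\qquad\tilde f=i[V_N,\Phi(u_{I\setminus\tilde B},w_{I\setminus\tilde B}-2M_{\tilde B})].
\]
The remainders are supported on $O(N)$ sites, and $\|j_N-j_0\|_\omega=0$. Hence
\begin{equation}\label{jda}
\|j-\delta(a)\|_\omega\le\|f\|_\omega+\|\tilde f\|_\omega+CN^{-1}.
\end{equation}

\medskip\noindent{\it Step 3: $f$ is rarely nonzero.}
The operator $f$ is imaginary and self-adjoint, so $\omega(f)=0$. We may subtract $\Phi(u',w')$ inside the commutator in \eqref{left}. By (c), this gives $\|f\|\le Cr$. Moreover, $f$ commutes with $u'$ and $w'$. By (b), it vanishes on the spectral subspace $\min(u',w')>4\Lambda$. Proposition \ref{prop:tech}(ii) gives
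\begin{equation}\label{rare}
\omega(f^2)\le Cr^2\Lambda N^{-1/2}.
\end{equation}

\medskip\noindent{\it Step 4: $f$ is almost orthogonal to everything on its right.}
We claim that
\begin{equation}\label{mart}
|\omega(fA)|\le CN^{-2}\|A\|\qquad\text{for all }A\in\cA_{[r+1,\infty)} .
\end{equation}
Fix an integer $n\ge1+2/\varepsilon$. Taylor's formula and (c) give
\[
f=\sum_{k=1}^n\frac{2^k}{k!}\;i[V_0,M_B^k]\;\partial_u^k\Phi(u',w')+O(r^{n+1}\Lambda^{-n}).
\]
The remainder is $O(N^{-2})$. The coefficients $\partial_u^k\Phi(u',w')$ are bounded and belong to $\cA_{[r+1,\infty)}$.

Expand $M_B^k$ into $r^k$ monomials $S^3_{y_1}\cdots S^3_{y_k}$. The points $y_i$ cut $[R,r+1]$ into at most $n+1$ pieces. One piece, say $[y,y+d]$, has length $d\ge r/(2n+2)$. Write the monomial as $PP'$, with $P\in\cA_{[1,y]}$ and $P'\in\cA_{[y+d,\infty)}$. Then
\[
i[V_0,PP']=i[V_0,P]\,P'.
\]
The operator $i[V_0,P]\in\cA_{(-\infty,y]}$ is imaginary and self-adjoint, so it has zero mean. The operator $P'\,\partial_u^k\Phi(u',w')A$ belongs to $\cA_{[y+d,\infty)}$. By Theorem \ref{thm:eq}(ii), the monomial contributes at most $Ce^{-cd}\|A\|$. Summing over the monomials proves \eqref{mart}.

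\medskip\noindent{\it Step 5: conclusion.}
We have $\|f\|_\omega^2\le2\sum_{x\ge0}|\omega(ff_x)|$. For $x<r+R$ use the Cauchy--Schwarz inequality and \eqref{rare}. For $r+R\le x\le2N$ we have $f_x\in\cA_{[r+1,\infty)}$, so \eqref{mart} applies. For $x>2N$ use clustering. The result is
\[
\|f\|_\omega^2\le Cr^3\Lambda N^{-1/2}+CrN^{-1}\le CN^{-1/2+5\varepsilon}.
\]
Steps 3--5 apply to $\tilde f$ with left and right exchanged. Combining \eqref{var}, \eqref{anorm} and \eqref{jda}, we get
\[
H_\beta(\eta,0)\le C\big(N^{-1/2+5\varepsilon}+\eta^2N^2\big).
\]
For small $\eta$ take $N=\lceil\eta^{-4/5}\rceil$. Then $H_\beta(\eta,0)\le C\eta^{2/5-4\varepsilon}$. Since $\varepsilon$ is arbitrary and $H_\beta(\eta,0)\le\mu(\mathbb R)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\mathfrak H$ be the real Hilbert space obtained by completing the local self-adjoint observables, modulo null vectors, in the norm $\|\cdot\|_\omega$. By \eqref{var}, it is enough to show that $j$ lies in the closure of the subspace $\{\delta(a)\}$. A subspace has the same weak closure and norm closure. So it suffices to find $a_N$ such that $\delta(a_N)$ converges weakly to a nonzero multiple of $j$.

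\medskip\noindent{\it Step 1: the trial observable.}
The vector current is $\bj_x=g\,\bS_x\times\bS_{x+1}$, and $j=j^3_0$. Put $\bM_I=\sum_{x\in I}\bS_x$ and
\[
\bM=\bM_{[1,N]},\qquad\bY=\sum_{1\le x<y\le N}\bS_x\times\bS_y,\qquad a_N=\frac1N\Re\,(\bY\times\bM)^3 .
\]
Here $\Re A=(A+A^*)/2$, the superscript denotes the third component, and operators are multiplied in the order written.

Let $\Pi$ exchange the spins at $x$ and $x+1$. Then $h_x=\frac g2\Pi-\frac g4$ and $\bS_x\times\bS_{x+1}=\frac i2(\bS_x-\bS_{x+1})\Pi$. For $1\le x<N$, the operator $\bY-\bS_x\times\bS_{x+1}$ commutes with $\Pi$. Hence $i[h_x,\bY]=\frac g2(\bS_x-\bS_{x+1})$, which telescopes, as in \cite{P14}. Adding the two boundary bonds,
\[
\delta(\bY)=\bj_0\times\bM_{[2,N]}+\bj_N\times\bM_{[1,N-1]}+\tfrac g2(\bS_1-\bS_N),\qquad\delta(\bM)=\bj_0-\bj_N .
\]
Thus $b:=\delta(a_N)$ is given by
\begin{equation}\label{b}
\begin{split}
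b=\frac1N\Re\Big[&(\bj_0\times\bM_{[2,N]})\times\bM+(\bj_N\times\bM_{[1,N-1]})\times\bM\\
&+\bY\times(\bj_0-\bj_N)+\tfrac g2(\bS_1-\bS_N)\times\bM\Big]^3 .
\end{split}
\end{equation}
The last term is quadratic in the spins. The others form a bounded number of {\it cubic} sums $N^{-1}\sum_{y,z=1}^N\varphi(y,z)\,Q_{y,z}$. In each of them $\varphi$ is real and bounded, and $Q_{y,z}$ is a product, in some order, of a component of $\bj_0$ or $\bj_N$, a component of $\bS_y$ and a component of $\bS_z$. All these factors have zero mean, by rotation invariance.

\medskip\noindent{\it Step 2: $\|b\|_\omega$ is bounded.}
We have $\omega(b)=0$ and $\|b\|\le CN$. By clustering, the terms with $|x|>2N$ in $\sum_x\omega(b_xb)$ are negligible. For $|x|\le2N$, two cubic sums contribute $N^{-2}$ times a sum of six-point functions, with one point fixed. This is $O(1)$ by Proposition \ref{prop:tech}(iv). The products that involve the quadratic term are $O(1/N)$, by the same bound with $n=4,5$.

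\medskip\noindent{\it Step 3: the weak limit.}
Let $o$ be local and self-adjoint with $\omega(o)=0$. We compute $\sca ob=\Re\sum_x\omega(o_xb)$ using Proposition \ref{prop:tech}(iv). The quadratic term contributes $O(1/N)$. In the cubic sums, the four-point functions can be replaced by their pairings, with a total error $O(1/N)$.

Suppose first that $o_x$ is paired with a spin $S^k_z$. The sum $\sum_x\omega(o_xS^k_z)$ is real, because $\sum_x\omega([o_x,S^k_z])=0$ by rotation invariance. The other factor is the expectation of a current times a spin. It is purely imaginary, because the antiunitary symmetry $\bS\mapsto-\bS$ preserves $\omega$ and $\bj$. So these pairings do not contribute to the real part.

Suppose next that $o_x$ is paired with the current. The other factor is $\omega(S^k_yS^l_z)=\delta_{kl}\,\omega(S^3_yS^3_z)$, which is real. The term with $\bY$ then gives zero, by antisymmetry in $k,l$. For the first two terms of \eqref{b}, use
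\[
[(\bj\times\bM')\times\bM]^3=\sum_{k=1}^3\big(j^kM'^{\,3}M^k-j^3M'^{\,k}M^k\big).
\]
For $\bM'=\bM_{[2,N]}$ or $\bM_{[1,N-1]}$ we have $N^{-1}\omega(M'^{\,k}M^l)\to\chi\,\delta_{kl}$. So each of the two terms contributes $(\chi-3\chi)\sca oj$ in the limit. Therefore
\[
\lim_{N\to\infty}\sca o{\delta(a_N)}=-4\chi\,\sca oj .
\]
By Step 2, $\delta(a_N)\to-4\chi j$ weakly in $\mathfrak H$. Since $\chi>0$ by Proposition \ref{prop:tech}(i), the proof is complete.
\end{proof}

\begin{rem}
Both parts use $\beta<\infty$, through exponential clustering and through magnetization fluctuations of order $\sqrt{|I|}$. For the isotropic antiferromagnet, the Bethe ansatz gives a nonzero Drude weight at zero temperature \cite{SS}. We do not prove that value here. If it is accepted as the value of $D_\infty$, Theorem \ref{thm:main}(ii) shows that the limits $\beta\to\infty$ and $\eta\to0$ do not commute.
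\end{rem}

\begin{proof}[Proof of Proposition \ref{prop:tech}]
(i) The argument is a quantum version of a smoothing device used for local limit theorems \cite{RR}. Write $M=M_I$, and let $F$ be a function with $|F|\le1$. For $x\in I$ we have $S^+_xF(M)=F(M-1)S^+_x$. The KMS condition gives
\[
\omega\big(A_xF(M)\big)=\omega\big(F(M-1)A'_x\big),\qquad A_x=S^-_xS^+_x,\quad A'_x=S^+_x\tau_{i\beta}(S^-_x).
\]
Taking $F=1$ shows that $\omega(A_x)=\omega(A'_x)=:c_0$, and $c_0>0$ by Theorem \ref{thm:eq}(iv). Let $\bar A$ and $\bar A'$ be the averages of $A_x-c_0$ and $A'_x-c_0$ over $x\in I$. Then
\[
c_0\,\omega\big(F(M)-F(M-1)\big)=\omega\big(F(M-1)\bar A'\big)-\omega\big(\bar AF(M)\big).
\]
By Theorem \ref{thm:eq}(ii),(iii), both $\omega(\bar A^2)$ and $\omega(\bar A'^*\bar A')$ are $O(1/|I|)$. By the Cauchy--Schwarz inequality, the right side is $O(|I|^{-1/2})$. Take for $F$ the indicator of $[m,\infty)$ to get the first claim. It implies $\omega(M;M)\ge c|I|$, and so $\chi>0$.

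(ii) The operator $\cH_I$ commutes with $\cS^\pm_I$. Hence $p_J=\rho_I(\cJ_I=J,\,M_I=m)$ is the same for all $m=-J,\dots,J$. Let $m_0\in\{0,\frac12\}$ be such that $2m_0$ has the parity of $|I|$. For every integer $k\ge0$,
\[
\rho_I(u_I=k)=\rho_I(w_I=k)=\sum_{J\ge k/2}p_J\le\rho_I(M_I=m_0).
\]
The bound on $\min(u_I,w_I)$ now follows from item (i) and from both inequalities in Theorem \ref{thm:eq}(iv). For the same reason $\rho_I(M_I)=0$, and
\[
\rho_I\big(\cJ_I(\cJ_I+1)\big)=3\rho_I(M_I^2)\le3\rho_I\big((M_I-\omega(M_I))^2\big)\le C\,\omega(M_I;M_I)\le C|I| .
\]
One more use of Theorem \ref{thm:eq}(iv) gives $\omega(\cJ_I^2)\le C|I|$.

Items (iii) and (iv) are proved in Appendices \ref{app:A} and \ref{app:B}.
\end{proof}

\section{Conclusions}\label{sec:concl}

The canonical Drude weight of a finite-range chain is determined by its Euclidean correlations, at every coupling and every temperature. At positive temperature it vanishes for the Heisenberg chain, for the XXZ chain with $|\lambda|\geq1$, and for all $q$-invariant chains. In the last class the vanishing is a consequence of symmetry alone.

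The conjecture of \cite{CZP,ZNP} for {\it general} non-integrable chains remains open. For arbitrary perturbations of the XXZ chain with $|\lambda|\ge1$ we only have the continuity statement of Corollary \ref{cor}. The exponent $2/5$ is not expected to be sharp, since diffusion would give $H_\beta(\eta,0)=O(\eta)$. At the isotropic point our argument gives no rate.

\appendix
\section{Adding one spin to an interval}\label{app:A}

We prove Proposition \ref{prop:tech}(iii). Let $x$ be the left end of $I$. Fix an irreducible subspace of spin $J'$ for $I'$, with basis as in \eqref{irrep}. Its tensor product with the spin at $x$ is the sum of two irreducible subspaces, of spin $J'\pm\frac12$; the second is absent if $J'=0$.

For $u+w=2J'+1$, the subspace $M_I=(u-w)/2$ is spanned by
\[
\phi_\up=|\!\up\rangle\otimes|u-1,w\rangle,\qquad\phi_\dn=|\!\dn\rangle\otimes|u,w-1\rangle ,
\]
where a vector with a negative label is omitted. Put
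\[
v_{u,w}=q^{w/2}\sqrt{[u]}\;\phi_\up+q^{-u/2}\sqrt{[w]}\;\phi_\dn .
\]
By \eqref{gen}, $\cS^-_I=S^-_xq^{-M_{I'}}+q^{S^3_x}\cS^-_{I'}$. Using \eqref{irrep} and $[w+1]=q^w+q^{-1}[w]$, one finds
\[
\cS^-_Iv_{u,w}=\sqrt{[u][w+1]}\;v_{u-1,w+1}.
\]
The vector $v_{2J'+1,0}$ has highest weight. So $(u_I,w_I)=(u,w)$ on $v_{u,w}$. On the orthogonal vector in the same subspace, $(u_I,w_I)=(u-1,w-1)$.

The pair $(u_{I'}+2S^3_x,w_{I'})$ equals $(u,w)$ on $\phi_\up$, and $(u-1,w-1)$ on $\phi_\dn$. On this subspace, the difference to be estimated is therefore $\Psi(u,w)-\Psi(u-1,w-1)$ times the difference of the projections onto $v_{u,w}$ and onto $\phi_\up$. Now
\[
\|v_{u,w}\|^2=q^w[u]+q^{-u}[w]=[u+w]\ge q^u[w].
\]
So the difference of the projections has norm $(q^{-u}[w]/[u+w])^{1/2}\le q^{-u}$. This also holds in the one-dimensional cases: the norm is $0$ if $w=0$, and $1$ if $u=0$. This proves the first claim.

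Reflecting $I$ and flipping all spins exchanges $\cS^+_I$ with $\cS^-_I$ and sends $M_I$ to $-M_I$. It thus exchanges $u_I$ with $w_I$, which gives the second claim.

\section{Bounds on static correlations}\label{app:B}

We prove Proposition \ref{prop:tech}(iv). Put $x_1=0$ and $d=\max_i\min_{k\ne i}|x_i-x_k|$. If $d$ is large, one factor is isolated. It commutes with the other factors, which split into a left group and a right group. Apply Theorem \ref{thm:eq}(ii) on both sides of the isolated factor. Since that factor has zero mean, the correlation is at most $Ce^{-cd}$.

Join two points if their distance is at most $d$. Every connected component has at least two points, so there are at most $\lfloor n/2\rfloor$ components. One of them contains the origin. The number of configurations with a given $d$ is therefore at most $CN^{\lfloor n/2\rfloor-1}(d+1)^n$. Summing over $d$ proves the first claim.

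For the second claim, let $d$ be the largest gap between consecutive points. If this gap separates one point from the other three, then the correlation and all three pairings are $O(e^{-cd})$. If it separates two points from two, then the correlation equals the corresponding pairing up to $O(e^{-cd})$, and the other two pairings are $O(e^{-cd})$. There are $O((d+1)^3)$ configurations with a given $d$, so the difference is summable.

\end{document}
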